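\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{con}[thm]{Convention}
\newtheorem{ntn}[thm]{Notation}

\title[Weak approximation on Calabi--Yau manifolds]{Line configurations and weak approximation on Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G12, 14J32; Secondary 14N20, 14J27, 11B30}

\begin{document}

\begin{abstract}
We study rational points on the Calabi--Yau manifolds given by $\sum x_i=\sum m_i/x_i=0$. These are realization spaces of line configurations with some points pinned, and they are also known as polygon spaces or banana manifolds. We show that in every sufficiently large dimension, every smooth member of this family with distinct integer parameters satisfies weak approximation at all primes not dividing an explicit discriminant. The real place can be included, apart from an explicit set of real points that occurs only for lopsided parameters. The proof uses expansion in $\mathrm{SL}_2(\FF_p)$ to rule out small orbits modulo $p$, and flops to separate the primes from one another.
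\end{abstract}

\maketitle

\section{Introduction}
A variety $V$ over $\QQ$ satisfies \emph{weak weak approximation} if $V(\QQ)$ is nonempty and dense in $\prod_{v\notin\Sigma}V(\QQ_v)$ for some finite set $\Sigma$ of places. This is much stronger than Zariski density: away from $\Sigma$, any finite list of congruences that can be met locally can be met by a rational point. Rational varieties have this property and abelian varieties do not. Between them lie the \emph{Calabi--Yau manifolds}, by which we mean smooth projective varieties of dimension $d\ge2$ with trivial canonical bundle and $h^i(\mathcal O)=0$ for $0<i<d$. In dimension $2$, Skorobogatov's conjecture on the Brauer--Manin obstruction predicts weak weak approximation for every K3 surface with a rational point.

Line configurations are a natural source of such varieties. Sink \cite{Sink} observed that when each line has three points and each point is on three lines, the degrees of the collinearity conditions add up to the anticanonical class. He showed that four of the $10_3$ configurations give K3 surfaces and, answering a question of Sturmfels \cite{Stu}, that rational realizations are dense in the real ones for three of these. This raises the question of how dense the rational realizations are in higher dimension, and at all places at once.

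The known results on Calabi--Yau manifolds stop short of weak weak approximation. There are examples with Zariski-dense rational points in every dimension \cite{Suz}. Some K3 surfaces have rational points that are dense in the real points, or in the $p$-adic points for certain $p$ \cite{SD,Pan,KNS}. Others have the Hilbert property \cite{CZ,GM}, which is a consequence of weak weak approximation. We have not found in the literature a positive-dimensional, non-uniruled variety known to satisfy weak weak approximation itself. We prove it for an entire family in each large dimension.

For $m=(m_1,\dots,m_n)\in\ZZ^n$, let $X=X_m\subset\GG_m^n$ be the variety
\begin{equation}\label{eq:X}
x_1+\dots+x_n=0,\qquad \frac{m_1}{x_1}+\dots+\frac{m_n}{x_n}=0,
\end{equation}
and define the integer
$$\Delta=\prod_i m_i\cdot\prod_{i<j}(m_i-m_j)\cdot\prod_{\pm}\left(\pm\sqrt{m_1}\pm\dots\pm\sqrt{m_n}\right).$$
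The variety $X$ parameterizes the weak realizations of a configuration in which some points are pinned, every other point is on three lines, and every line has three points (Remark~\ref{rem:config}). If $\Delta\ne0$, its quotient by scaling is an open subset of a Calabi--Yau manifold $\overline X$ of dimension $n-3$ (Proposition~\ref{prp:CY}). These manifolds are familiar under other names. They are the complexified moduli spaces of plane polygons with side lengths $\sqrt{m_i}$ \cite[\S6.8]{KS}, and they govern the banana Feynman integrals \cite{BFKNS}. For $n=6$ they are the threefolds of Hulek and Verrill \cite{HV}.

\begin{thm}\label{thm:main}
There is an absolute constant $N$ such that the following holds for all $n\ge N$ and all $m\in\ZZ^n$ with $\Delta\neq0$.
\begin{enumerate}[label=(\roman*)]
\item $X(\QQ)$ is dense in $\prod_{p\nmid\Delta}X(\QQ_p)$.
\item $X(\QQ)$ is dense in $X(\RR)\times\prod_{p\nmid\Delta}X(\QQ_p)$, except possibly when the $m_i$ all have the same sign and one $\sqrt{|m_i|}$ exceeds the sum of the others. In that case, density holds after removing from $X(\RR)$ the points at which all but one of the $x_i$ have the same sign.
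\end{enumerate}
\end{thm}

\begin{cor}\label{cor:wwa}
For $n\ge N$ and $\Delta\ne0$, the Calabi--Yau manifold $\overline X$ satisfies weak weak approximation and has the Hilbert property. Every solution of \eqref{eq:X} modulo an integer prime to $\Delta$ is the reduction of a rational solution.
\end{cor}

As in \cite{Sink}, rational points come from sections of elliptic fibrations. The translations of these fibrations generate a large group, and there are two obstacles to using it.

The first is that the group might have small orbits modulo $p$. For the Markoff surface, Bourgain, Gamburd, and Sarnak \cite{BGS} enlarge an orbit by passing to fibers on which the translation has larger and larger order, and a divisibility theorem of Chen \cite{Chen} removes the small orbits that remain. We borrow the first idea. On an elliptic surface, however, $T$ fibers only guarantee one on which the order is about $T^{1/3}$. We recover this loss by using many commuting translations. Their orbits are Cartesian products, to which an incidence theorem of Bourgain \cite{Bou} applies.

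The second obstacle is that a birational map moves a point at all places simultaneously. We show that motion along a flopping curve can be carried out at a single prime.

In Section~\ref{sec:ell}, we describe $\overline X$ and its elliptic fibrations. In Section~\ref{sec:modp}, we show that orbits modulo $p$ are large. In Section~\ref{sec:flop}, we use additive fibers to move a $p$-adic point exactly onto a flopping curve, and we deduce that boundedly many of its coordinates can be changed at will. In Section~\ref{sec:dense}, we treat points with non-unit coordinates and the real place, and prove Theorem~\ref{thm:main}.

Throughout, $\Delta\neq0$, the integer $n$ is larger than the absolute constants that appear, and $p$ is a prime not dividing $\Delta$. Since the $m_i$ are distinct and nonzero modulo $p$, we have $p>n$, so $p$ is large as well.

\section{Polygons and their elliptic fibrations}\label{sec:ell}

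\begin{ntn}
Put $y_i=m_i/x_i$. We call the vector $z_i=(x_i,y_i)$ the $i$-th \emph{side} and $m_i$ its \emph{mass}, so \eqref{eq:X} says that the sides form a closed polygon. We often refer to a side by its index. For a set $B$ of indices, write
$$z_B=(x_B,y_B)=\sum_{i\in B}z_i,\qquad m_B=x_By_B.$$
A \emph{rotation} is a map $(x,y)\mapsto(\lambda x,y/\lambda)$.
\end{ntn}

Since the masses are distinct, two sides never add up to zero, and a given sum arises from at most two positions of a given pair of sides. The Jacobian of \eqref{eq:X} drops rank only when all sides are parallel, which forces $\sum\pm\sqrt{m_i}=0$. So this does not happen, and $X$ is smooth. All of these statements also hold modulo $p$. The next result is well known (see \cite{HV,KS}), and we include a short proof.

\begin{prp}\label{prp:CY}
$X/\GG_m$ is a dense open subset of a geometrically irreducible Calabi--Yau manifold $\overline X$ of dimension $n-3$.
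\end{prp}

\begin{proof}
Let $\Pi$ be the permutohedral toric variety, which resolves the Cremona transformation of $\PP^{n-1}$. Let $H,H'$ be the pullbacks of the two hyperplane classes. Each boundary divisor occurs in exactly one of the pullbacks of $\{x_n=0\}$ and $\{y_n=0\}$, with multiplicity $1$, so $H+H'=-K_\Pi$. The equations \eqref{eq:X} are sections of $H$ and $H'$; let $\overline X$ be their zero scheme.

The boundary orbits correspond to ordered partitions $(B_1,\dots,B_k)$ with $k\ge2$. On such an orbit the equations become $x_{B_1}=0$ and $y_{B_k}=0$. These involve disjoint variables, so they define a scheme that is empty or smooth of codimension $2$. Hence $\overline X$ is a smooth complete intersection with trivial canonical bundle, and $X/\GG_m$ is dense in it. The sheaves $\mathcal O(-H)$ and $\mathcal O(-H')$ have no cohomology, and $\omega_\Pi$ has cohomology only in degree $n-1$. The Koszul complex therefore gives $h^0(\mathcal O_{\overline X})=1$ and $h^i(\mathcal O_{\overline X})=0$ for $0<i<n-3$.
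\end{proof}

\begin{rem}\label{rem:config}
Take a trivalent tree with $n$ leaves. To each edge assign a point that moves on its own vertical line, spanned by two pinned points. At each inner vertex, require the three points to be collinear. This is a linear relation among their heights, with nonzero coefficients. Eliminating the inner edges and rescaling leaves the single relation $\sum x_i=0$ among the leaves. A second tree gives $\sum y_i=0$. The projectivity $y_i=m_i/x_i$ is a composite of two perspectivities with pinned centers, through a point moving on an auxiliary pinned line. In the resulting configuration every line has three points and every moving point is on three lines. Its weak realizations, in the sense of \cite{Sink}, with the points of both trees in the affine plane, form the variety $X$.
\end{rem}

For $2\le|B|\le n-3$, the \emph{fold} $r_B$ is the birational involution of $X$ given by
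$$(x_i,y_i)\mapsto\left(y_i\,\frac{x_B}{y_B},\ x_i\,\frac{y_B}{x_B}\right)\qquad(i\in B),$$
the other sides being fixed. It preserves $z_B$. Folds of quadrilaterals go back to Darboux; see \cite{BH}, and \cite{CD} for pentagons. The general case appears in \cite[\S6.8]{KS}, where it is credited to Panov and Zvonkine.

Consider three sides of masses $a,b,c$ with a prescribed sum of mass $d\ne0$. Their $x$-coordinates identify such triples with the points off the triangle $uvw=0$ of the plane cubic
$$C(a,b,c;d):\quad (u+v+w)(avw+buw+cuv)=d\,uvw.$$
This cubic meets the triangle in six \emph{base points}: the vertices, $P_1=[0:1:-1]$, $P_2=[1:0:-1]$, and $P_3=[1:-1:0]$. Folding the first two sides is the involution given by projection from $P_3$, and folding the last two is given by projection from $P_1$. On a smooth cubic, their composite $\tau$ is therefore translation by $P_1-P_3$.

\begin{lem}\label{lem:torsion}
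Let $a,b,c$ be distinct nonzero elements of an algebraically closed field of characteristic other than $2$ and $3$.
\begin{enumerate}[label=(\roman*)]
\item For $d\ne0$, the cubic $C(a,b,c;d)$ is irreducible, and it is smooth for all but at most four such $d$.
\item For $T\ge1$, there are at most $T^3$ values of $d$ for which the cubic is smooth and $\tau$ has order at most $T$.
\end{enumerate}
\end{lem}

\begin{proof}
A line contained in the cubic meets the triangle only in base points. So it is $u+v+w=0$, which forces $d=0$, or up to symmetry it is $u+v=0$, which forces $a=b$. The cubic is smooth at the base points. For $d\neq0$, the three sides are parallel at any singular point, so $d=(\sqrt a\pm\sqrt b\pm\sqrt c)^2$. This proves (i).

Blowing up each $P_i$ once and each vertex twice gives a rational elliptic surface over the $d$-line. Its reducible fibers are an $\mathrm I_6$ at $d=\infty$ and the union of a line and a smooth conic at $d=0$. Take $O=P_3$ as the zero section and put $P=P_1$. These sections are disjoint. They meet the same component at $d=0$, and components at distance $2$ at $d=\infty$. By the height formula \cite[\S11]{SS}, $\langle P,P\rangle=2-\frac43=\frac23$. The same formula gives $\frac23k^2\ge2+2(kP\cdot O)-\frac43$, so $(kP\cdot O)\le k^2/3$. Summing over $1\le k\le T$ proves (ii).
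\end{proof}

In particular, if $a,b,c\in\QQ$ and $d$ is transcendental, then the cubic is smooth and $\tau$ has infinite order.

We also allow the middle side to be a block of sides. Let $i\ne l$, and let $M$ be a set of one or three further indices. Fixing the remaining sides, and fixing the sides in $M$ up to a common rotation, fibers $X$ in the cubics $C(m_i,m_M,m_l;m_{\{i,l\}\cup M})$. The generic fiber is smooth, and
$$\tau_{i,M,l}=r_{\{i\}\cup M}\circ r_{M\cup\{l\}}$$
acts on it as $\tau$. We call these maps \emph{translations}.

\begin{con}
A point of $X(\QQ_v)$ is \emph{generic} if it lies on no proper subvariety defined over $\QQ$. Generic points are dense by Baire's theorem. Birational automorphisms defined over $\QQ$ permute them and are local homeomorphisms near them. Any $n-3$ coordinates of a generic point are algebraically independent.
\end{con}

\section{Orbits modulo \texorpdfstring{$p$}{p}}\label{sec:modp}
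In this section, $x\in X(\QQ_p)$ is generic. A side is a \emph{unit} if $x_i\in\ZZ_p^\times$, and its \emph{residue} is then $x_i\bmod p$. Suppose that $j$ and $l$ are unit sides with residues $u$ and $t$, and let $\mu=m_l/m_j$, which is not $0$ or $1$ modulo $p$. The fold $r_{jl}$ replaces these residues by
\begin{equation}\label{eq:fold}
g_t(u)=\frac{t(u+t)}{\mu u+t}\quad\text{and}\quad\frac{\mu u(u+t)}{\mu u+t},\qquad\text{where } g_t=\begin{pmatrix}1&t\\ \mu/t&1\end{pmatrix}.
\end{equation}
Both sides remain units provided that $g_t(u)\ne0,\infty$.

\begin{dfn}
Let $I$ be a set of unit sides of $x$, and let $\Gamma_I$ be the group generated by the $r_{jl}$ with $j,l\in I$. For $j\in I$, let $A_j(I)\subseteq\FF_p^\times$ be the set of residues of $(\gamma x)_j$, as $\gamma$ runs over those elements of $\Gamma_I$ for which all sides of $\gamma x$ in $I$ are units. We say that $I$ is \emph{$T$-rich} if $|A_j(I)|\ge T$ for some $j$, and \emph{full} if it is $0.99p$-rich.
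\end{dfn}

Richness depends only on the sides in $I$ and passes to larger sets of unit sides. It is witnessed by finitely many $\gamma$, so it persists under small perturbations among generic points. Disjoint sets can be moved independently.

We first find sets of bounded richness, then show that richness can be handed on at some cost, and finally that it grows.

\begin{lem}\label{lem:start}
Let $T$ be a positive integer. A set $I$ of at least $2(T+2)^2+2$ unit sides, not all parallel modulo $p$, is $T$-rich.
\end{lem}

\begin{proof}
Suppose not, and work in $\FF_p^2$, where the $z_l$ are distinct points. By the definition of a fold, the new residue of $j$ under $r_{jl}$ determines the slope of $z_j+z_l$. So this vector has fewer than $T$ slopes other than $0$ and $\infty$. Allowing one more line for $z_j$ itself, we find that all $z_l$ with $l\in I$ lie on at most $T+2$ lines through $-z_j$.

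It follows that for $j\ne j'$, all but $(T+2)^2$ of the $z_l$ lie on the line joining $-z_j$ to $-z_{j'}$. Any two such lines therefore share two points and coincide. This common line contains every $-z_j$ and some $z_l$, so it passes through the origin. Thus all the sides are parallel, a contradiction.
\end{proof}

\begin{lem}\label{lem:spread}
Let $T\ge1$. Suppose that $I$ is $2100kT^3$-rich and that $I_1,\dots,I_k$ are triples of unit sides, disjoint from $I$ and from each other. Then some element of $\Gamma_{I\cup I_1\cup\dots\cup I_k}$ keeps all these sides units and makes every $I_h$ $T$-rich.
\end{lem}

\begin{proof}
Let $j$ witness the richness of $I$. Give $j$ a residue $u\in A_j(I)$, and then fold it with one side from each of $I_1,\dots,I_k$ in turn. By \eqref{eq:fold}, the residue of $j$ is at each stage a M\"obius function of $u$. All sides remain units if we exclude $2k$ values of $u$.

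The new residue of the folded side in $I_h$ is a function of $u$ of degree $2$. The other two sides of $I_h$ have nonzero sum, so $m_{I_h}\bmod p$ is a nonconstant function of $u$ of degree at most $4$. By Lemma~\ref{lem:torsion}, after excluding $4k(5+(2T+6)^3)$ more values, the cubic of each $I_h$ is smooth modulo $p$ and $\tau$ has order greater than $2T+6$ on it. Fewer than $2100kT^3$ values have been excluded, so a suitable $u$ exists.

Translation commutes with reduction on a cubic with good reduction. Each reduced $\tau$-orbit has more than $2T$ points off the triangle, and a given residue of the first side occurs at most twice. So $I_h$ is $T$-rich.
\end{proof}

\begin{thm}[Bourgain {\cite[Proposition 1]{Bou}}]\label{thm:bourgain}
For all $\varepsilon>0$ and $r>1$ there is $\delta_0>0$ with the following property. Let $p$ be a large prime, $\Omega\subset\FF_p$, and $G\subset\mathrm{SL}_2(\FF_p)$. Suppose that $|\Omega|$ is sufficiently large, that $|\Omega|<p^{1-\varepsilon}$ and $|\Omega|<|G|^r$, and that every coset of a proper subgroup contains fewer than $|G|^{1-\varepsilon}$ elements of $G$. Then
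$$\#\{(u,g)\in\Omega\times G\mid g(u)\in\Omega\}<|\Omega|^{1-\delta_0}|G|.$$
\end{thm}

Hu \cite{Hu} has applied this theorem to families of the shape $g_t$ in a different problem. For very large sets we use instead the multiplicity argument of Sarnak and Xue \cite{SX}.

\begin{lem}\label{lem:grow}
There are absolute constants $\delta>0$ and $T_1$ such that for $T\ge T_1$, the union of two disjoint $T$-rich sets is $T^{1+\delta}$-rich or full.
\end{lem}

\begin{proof}
Let $A,A'\subseteq\FF_p^\times$ be sets of $\lceil T\rceil$ residues attained by a side from each set. Put $E=\{g_t(u)\mid u\in A,\ t\in A'\}\subseteq\PP^1(\FF_p)$. By \eqref{eq:fold}, the union is $(|E|-2)$-rich. Note that $p>T_1$.

Suppose first that $T\le p^{0.9}$. Let $G=\{g_1^{-1}g_t\mid t\in A'\}\subset\mathrm{SL}_2(\FF_p)$. For $\alpha,\beta\in\PP^1(\overline\FF_p)$, the condition $g_t(\alpha)=\beta$ reads
$$\alpha_0\beta_0t^2+(\alpha_1\beta_0-\alpha_0\beta_1)t-\mu\alpha_1\beta_1=0,$$
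where $\alpha=\alpha_1/\alpha_0$ and $\beta=\beta_1/\beta_0$. This polynomial is never identically zero. By Dickson's classification, a proper subgroup of $\mathrm{SL}_2(\FF_p)$ has order at most $120$ or preserves a set of one or two points of $\PP^1(\overline\FF_p)$. So each of its cosets contains at most $120$ elements of $G$.

Take $\delta_0$ from Theorem~\ref{thm:bourgain} with $\varepsilon=1/20$ and $r=2$, and let $\delta=\min(\delta_0,1/20)$. If $|E|-2<T^{1+\delta}$, then $\Omega=(A\cup g_1^{-1}E)\cap\FF_p$ has at most $3T^{1+\delta}<p^{0.95}$ elements. Each $g\in G$ maps at least $T-1$ points of $A$ into $\Omega$. The theorem gives $T-1<3T^{1-\delta^2}$, which is false for large $T$.

Now suppose that $T>p^{0.9}$. Let $\Theta=\sum_{t\in A'}g_t$ act on the functions of mean zero on $\PP^1(\FF_p)$. This is an irreducible representation of $\mathrm{PGL}_2(\FF_p)$ of dimension $p$, so it occurs $p$ times in the regular representation. In $\mathrm{PGL}_2$ we have $g_t^{-1}=g_{-t}$. Taking the trace of $(\Theta\Theta^*)^3$ in the regular representation gives $\|\Theta\|^6\le p^2W$, where $W$ is the number of pairs of triples $(a,b,c)\in A'\times(-A')\times A'$ whose products $g_ag_bg_c$ agree up to sign. With $\alpha=a/b$ and $\beta=b/c$, we have
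$$g_ag_bg_c=\begin{pmatrix}1-\mu+\mu(1+\alpha)(1+\beta)&c\,(1+\mu\alpha+\beta+\alpha\beta)\\[2pt] \frac{\mu}{a}(1+\alpha+\mu\beta+\alpha\beta)&1-\mu+\frac{\mu}{\alpha\beta}(1+\alpha)(1+\beta)\end{pmatrix}.$$

Call a triple \emph{special} if $(1+\alpha)(1+\beta)=0$ or this matrix is diagonal. In the first case the matrix is $(1-\mu)g_c$ or $(1-\mu)g_a$. In the second, $\alpha=\beta$ is a root of $\alpha^2+(1+\mu)\alpha+1$. So there are $O(T^2)$ special triples, and each matrix comes from $O(T)$ of them. For any other triple, the diagonal entries determine $\alpha\beta$ and $\alpha+\beta$, and a nonzero off-diagonal entry then determines $a$ or $c$. So each matrix comes from at most two such triples. Hence $W=O(T^3)$ and $\|\Theta\|^2=O(p^{2/3}T)$.

Let $F$ be the complement of $E$. Since $g_tA$ is disjoint from $F$ for every $t\in A'$, separating off the constant parts of the indicator functions of $A$ and $F$ gives
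$$\frac{|A'||A||F|}{p+1}\le\|\Theta\|\sqrt{|A||F|}.$$
Thus $|F|=O(p^{8/3}T^{-2})=O(p^{13/15})$, and the union is full.
\end{proof}

\begin{prp}\label{prp:full}
For each $k\geq1$ there is a constant $K(k)$ with the following property. If $I$ is a set of $K(k)$ unit sides of $x$, not all parallel modulo $p$, then for some $\gamma\in\Gamma_I$, the set $I$ contains $k$ disjoint sets that are full for $\gamma x$.
\end{prp}

\begin{proof}
Choose an integer $r$ with $(1+\delta)^r\ge8$ and an integer $T_0\ge\max(T_1,2100k2^r)^4$. Put $R=3\cdot2^r$. Suppose that some set is $T$-rich with $T\ge T_0$, and that we are given at most $k$ further disjoint sets of $R$ unit sides. Cut them into triples. By Lemma~\ref{lem:spread}, we can make every triple $T^{1/4}$-rich, keeping all the sides involved units. By $r$ rounds of Lemma~\ref{lem:grow}, each of the given sets is then $T^2$-rich or full.

For $K(k)$ large, Lemma~\ref{lem:start} shows that $I$ contains a $T_0$-rich set together with $k+2$ further disjoint sets of size $R$. Apply the step above to the first of these, and then back and forth between the first two. The richness is squared each time and cannot exceed $p$, so one of the two becomes full. Since $p>K(k)$, we may assume that $0.99p\ge T_0$. One more step makes the other $k$ sets full.
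\end{proof}

\section{Flops and the independence of primes}\label{sec:flop}
Fix a finite set $S$ consisting of $\infty$ and some primes not dividing $\Delta$. Let $\chi$ be the indicator function of the closure of $X(\QQ)$ in $\prod_{v\in S}X(\QQ_v)$. In this section we also fix $p\in S$. We write points of the product as $(\xi,x)$, where $x\in X(\QQ_p)$ and $\xi$ collects the other components. \emph{All components of $\xi$ are assumed generic.} For generic $x$ and any birational automorphism $\gamma$ defined over $\QQ$, we have
\begin{equation}\label{eq:inv}
\chi(\gamma\xi,\gamma x)=\chi(\xi,x).
\end{equation}
Our aim is to change $x$ without changing $\xi$ or $\chi$.

The $\QQ_p$-points of an elliptic curve form a profinite group. So on a smooth fiber, the power $\tau^t$ of a translation makes sense for $t\in\widehat\ZZ$, and in particular for $t$ in the direct factor $\ZZ_p$.

\begin{lem}\label{lem:flow}
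For each translation $\tau$ there is an integer $e$, depending only on the fibers through $\xi$, with the following property. If $x$ lies on a smooth fiber, $t\in p^e\ZZ_p$, and $\tau^tx\in X$, then $\chi(\xi,\tau^tx)=\chi(\xi,x)$.
\end{lem}

\begin{proof}
For a prime $q\ne p$, the pro-$p$ part of the group of $\QQ_q$-points of an elliptic curve is finite. Choose $p^e$ to kill these groups for the fibers through $\xi$. If $\tau$ has finite order on the real fiber, let $p^e$ also be divisible by the $p$-part of that order.

Let $k$ be an integer tending to $t$ in $\widehat\ZZ$. Then $\tau^kx\to\tau^tx$ and $\tau^k\xi_q\to\xi_q$. At each stage $k$ is only required to lie in an arithmetic progression of even integers. By Kronecker's theorem, we can also arrange that $\tau^k\xi_\infty\to\xi_\infty$. Since $\tau$ is an automorphism over $\QQ$ of the family of smooth cubics, $\chi(\xi,x)=1$ implies $\chi(\xi,\tau^tx)=1$. For the converse, use $-t$.
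\end{proof}

Call $x\in X(\QQ_p)$ \emph{regular} if it has two non-parallel sides $i,j$ such that $m_{\{i,j,l\}}$ is transcendental for every other $l$. Generic points are regular.

\begin{lem}\label{lem:const}
The function $\chi(\xi,\cdot)$ is constant near every regular point $x$.
\end{lem}

\begin{proof}
The $x_l$ with $l\ne i,j$ are local coordinates at $x$, and the fiber of $\tau_l=\tau_{i,\{j\},l}$ is the $l$-th coordinate axis. This fiber is smooth, and $\tau_l$ has infinite order on it. Using the formal logarithm, we see that for small $t\in\ZZ_p$, the point $\tau_l^tx'$ is analytic in $(t,x')$ near $(0,x)$, with nonzero $t$-derivative. By the inverse function theorem, the points $\prod_l\tau_l^{t_l}x$ with all $t_l$ small fill a neighborhood of $x$. Now apply Lemma~\ref{lem:flow}.
\end{proof}

If $z_B=0$, the sides in $B$ form a closed polygon, which can be rotated freely. This traces out a rational curve in $X$ along which $r_B$ is undefined. The fold flops this curve, and the next lemma uses the flop to turn local constancy into constancy along the curve.

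\begin{lem}\label{lem:flop}
Let $x^*\in X(\QQ_p)$ satisfy $z_B=0$, where $|B|=4$. Suppose that $B$ and its complement each contain two non-parallel sides, and that $\chi(\xi,\cdot)$ has the constant value $c$ near $x^*$. Let $x^\lambda$ be obtained from $x^*$ by rotating the sides in $B$ by $\lambda\in\QQ_p^\times$. Then there are generic points $x$ arbitrarily close to $x^\lambda$ with $\chi(\xi,x)=c$.
\end{lem}

\begin{proof}
For $\kappa\in\QQ_p^\times$, let $\hat x\in X(\QQ_p)$ be obtained from $x^*$ by replacing $z_i^*$ with $(\kappa y_i^*,x_i^*/\kappa)$ for $i\in B$. Two sides have nonzero sum, so the mass of any triple meeting both $B$ and its complement is a nonconstant function of $\kappa$. Hence $\hat x$ is regular for all but countably many $\kappa$. Fix such a $\kappa$. By Lemma~\ref{lem:const}, $\chi(r_B\xi,\cdot)$ has a constant value $c'$ near $\hat x$.

By the hypothesis on non-parallel sides, $z_B\colon X\to\mathbb A^2$ is a submersion at $x^\lambda$. So there are points $x\to x^\lambda$ with $y_B\ne0$ and $x_B/y_B=\kappa\lambda$, and for these $r_Bx\to\hat x$. Perturb them to be generic. By \eqref{eq:inv}, they eventually satisfy $\chi(\xi,x)=\chi(r_B\xi,r_Bx)=c'$. The case $\lambda=1$ shows that $c'=c$.
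\end{proof}

Section~\ref{sec:modp} only lets us reach $z_B=0$ modulo $p$. To reach it exactly, we need a translation whose orbit fills a whole residue disc. On a fiber with good reduction this is a condition of Wieferich type, which we cannot control. On an additive fiber it always holds.

\begin{lem}\label{lem:additive}
Let $x$ be generic and $\tau=\tau_{i,M,l}$, where all the sides involved are units. Put $(a,b,c)=(m_i,m_M,m_l)$ and $(s,s')=z_i+z_M+z_l$. Suppose that modulo $p$,
\begin{equation}\label{eq:additive}
(a+c-b)^2=4ac,\qquad s\ne0,\qquad s'=0,\qquad z_M\text{ is not parallel to }z_l.
\end{equation}
Then for $t\in p\ZZ_p$, the point $\tau^tx$ lies in $X$ and these sides keep their residues. Moreover, $t\mapsto(\tau^tx)_i$ maps $p\ZZ_p$ onto $x_i+p\ZZ_p$.
\end{lem}

\begin{proof}
Since $a\not\equiv c$, the mass $b$ is a unit, and so is $x_M$. In the coordinates $u=x_i$ and $w=x_l$, the fiber is $(s-u-w)(s'-a/u-c/w)=b$. With $h=ss'+a+c-b$, this reads
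$$(c-s'w)u^2+(hw-cs-s'w^2)u+aw(w-s)=0.$$
One fold fixes $w$ and is given by
$$u\mapsto-u+\frac{cs-hw+s'w^2}{c-s'w}.$$
The other is obtained by exchanging $u$ with $w$ and $a$ with $c$. As $p\mid s'$, these formulas define analytic automorphisms of $\ZZ_p^2$. They are affine modulo $p$ and at most quadratic modulo $p^2$, so the same holds for $\tau$.

Modulo $p$, the linear part of $\tau$ has determinant $1$ and trace $h^2/ac-2=2$. A fixed point modulo $p$ would be fixed by both folds, giving $2cu+hw=cs$ and $hu+2aw=as$. Since $h^2=4ac$ and $s\neq0$, this forces $h=2a$ and then $a=c$. So there is no fixed point modulo $p$.

Write $\tau\equiv\Lambda+pg\pmod{p^2}$, where $\Lambda$ is a unipotent affine map over $\ZZ_p$ with linear part $\Lambda_0$, and $\deg g\le2$. Then
$$\tau^p(P)\equiv\Lambda^pP+p\sum_{k=0}^{p-1}\Lambda_0^{p-1-k}g(\Lambda^kP)\pmod{p^2}.$$
The summand is a polynomial in $k$ of degree at most $5$, so the sum vanishes modulo $p$. As a $3\times3$ matrix, $\Lambda=1+\nu$ with $\nu^3=0$. Hence $\tau^p\equiv\mathrm{id}+p\eta\pmod{p^2}$, where $\eta=(1-\nu/2)\nu$. This vector field has no zero modulo $p$, because $\Lambda$ has no fixed point modulo $p$. By Taylor expansion and induction on $j\ge1$, we get $\tau^{kp^j}\equiv\mathrm{id}+kp^j\eta\pmod{p^{j+1}}$. Therefore
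$$\|\tau^tP-\tau^{t'}P\|=|t-t'|\qquad(t,t'\in p\ZZ_p).$$
In particular $u$, $w$, and $x_M$ keep their residues, and hence so do the sides in $M$. By the last condition in \eqref{eq:additive} and Hensel's lemma, $u$ is an isometric coordinate on the residue disc of the fiber. Thus $t\mapsto(\tau^tx)_i-x_i$ is an isometry of the compact space $p\ZZ_p$ into itself, and so is onto.
\end{proof}

\begin{ntn}
Let $x$ be generic and $U\subseteq X(\QQ_p)$ open. We write $x\leadsto U$ if for every $\xi$ there is a generic $x'\in U$ with $\chi(\xi,x')=\chi(\xi,x)$.
\end{ntn}

If $x\leadsto U$, and $x'\leadsto V$ for every generic $x'\in U$, then $x\leadsto V$. By \eqref{eq:inv}, $\gamma x\leadsto U$ implies $x\leadsto\gamma^{-1}U$. We use these two rules without further comment.

\begin{lem}\label{lem:one}
Let $j$ be a unit side of a generic point $x$, and let $I\not\ni j$ be a union of eleven disjoint full sets. For any $u\in\QQ_p^\times$ and $\varepsilon>0$,
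$$x\leadsto U=\{x'\mid |x'_j-u|<\varepsilon\text{ and }|x'_h-x_h|<\varepsilon\text{ for all }h\notin I\cup\{j\}\}.$$
\end{lem}

\begin{proof}
Folds within $I$ preserve $U$, so we may apply them freely. Each full set has a side whose residue can be prescribed outside a set of size at most $0.01p$, independently of the others.

Take five of these eleven sides. Two of them, $i$ and $l$, have masses $a,c$ with $ac$ a square modulo $p$. Let $M$ consist of the other three. We first find residues satisfying \eqref{eq:additive}. Choose $b\in\FF_p$ with $(a+c-b)^2=4ac$; it is nonzero since $a\ne c$. Choose $y_i,y_M,y_l\in\FF_p^\times$ with sum zero such that
$$a/y_i+b/y_M+c/y_l\ne0,\qquad by_l^2\ne cy_M^2.$$
This excludes at most seven points of a projective line. By Lemma~\ref{lem:torsion}(i) and Hasse's bound, the three sides in $M$ can have total mass $b$, and a rotation gives them the chosen $y_M$.

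The conditions \eqref{eq:additive} are preserved by rotating all five sides, and all but $0.05p$ of these rotations are attainable. So we can arrange \eqref{eq:additive} with the residue of $i$ prescribed outside a set of size $0.05p$. Treat five more sides $i',M',l'$ in the same way, and let $i''$ be the eleventh.

Put $B=\{i,i',i'',j\}$. The residues of $i,i',i''$ with $z_B\equiv0$ correspond to the points off the triangle of the irreducible cubic $C(m_i,m_{i'},m_{i''};m_j)$. There are at least $p-2\sqrt p-6$ of them. Each residue of a given side occurs at most twice, so at most $0.22p$ are unattainable. At most six have $z_i$ parallel to $z_{i'}$. We may therefore assume that modulo $p$, both groups of five satisfy \eqref{eq:additive}, that $z_B=0$, and that $z_i$ and $z_{i'}$ are not parallel.

By Hensel's lemma, we can make $z_B=0$ exactly by moving $x_i$ and $x_{i'}$ within their residue discs. Let $\tau=\tau_{i,M,l}$ and $\sigma=\tau_{i',M',l'}$; these move disjoint sets of sides. By Lemma~\ref{lem:additive}, there are $t,t'\in p\ZZ_p$ such that $x^*=\tau^t\sigma^{t'}x$ satisfies $z_B=0$.

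Given $\xi$, take $e\ge1$ as in Lemma~\ref{lem:flow} for both translations. Choose integers $k\equiv t$ and $k'\equiv t'\pmod{p^e}$, and put $\gamma=\tau^k\sigma^{k'}$. The cubics of $\tau$ and $\sigma$ through $\gamma\xi$ are the same as those through $\xi$, so the same $e$ serves for $\gamma\xi$. By \eqref{eq:inv} and Lemma~\ref{lem:const}, $\chi(\gamma\xi,\cdot)$ has the constant value $\chi(\xi,x)$ near $\gamma x$. The map $\tau^{t-k}\sigma^{t'-k'}$ preserves this function and takes a neighborhood of $\gamma x$ homeomorphically onto a neighborhood of $x^*$. So the function has the same constant value near $x^*$.

The sides in $M\cup\{l\}$ are not all parallel, so Lemma~\ref{lem:flop} applies. With $\lambda=u/x_j$, it gives a generic $x'\in U$ with $\chi(\gamma\xi,x')=\chi(\xi,x)$. Then $\gamma^{-1}x'\in U$ is the required point.
\end{proof}

\begin{dfn}
A set of sides of $x$ is a \emph{reservoir} if, after multiplying $x$ by a power of $p$, they are units and are not all parallel modulo $p$. Put $L(k)=K(12k)$.
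\end{dfn}

\begin{prp}\label{prp:steer}
Let $I$ be a reservoir of size $L(k)$ for a generic point $x$, and let $J$ be a set of $k$ indices disjoint from $I$. For any nonempty open $V\subseteq(\QQ_p^\times)^J$,
$$x\leadsto\{x'\mid(x'_j)_{j\in J}\in V\}.$$
\end{prp}

\begin{proof}
Scaling by $p$ is an automorphism of $X$ over $\QQ$, so we may assume that the sides in $I$ are units. By Proposition~\ref{prp:full}, we may assume that $I$ contains $12k$ disjoint full sets. Assign twelve to each $j\in J$, and shrink $V$ to a product of discs $V_j$.

If $j$ is a unit side, Lemma~\ref{lem:one} moves $x_j$ into $V_j$. Otherwise, fold $j$ with a side $l$ from its twelfth set. By \eqref{eq:fold}, read over $\QQ_p$, this makes $j$ a unit side. Folding back applies the invertible map $g_t$ to its coordinate, where $t=(r_{jl}x)_l$. So we choose $u\in\QQ_p^\times$ with $g_t(u)\in V_j$, apply Lemma~\ref{lem:one} with this $u$, and fold back.

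In both cases, the other sides in $J$ and the sets assigned to them move arbitrarily little. We can therefore treat the elements of $J$ one after another.
\end{proof}

\section{Density of rational points}\label{sec:dense}
A $p$-adic point close to the boundary of $X$ need not have a reservoir. We can create one by moving boundedly many sides.

\begin{lem}\label{lem:levels}
Let $L\ge3$ and $n\ge2L+3$, and let $x\in X(\QQ_p)$ be generic. There are a set $J_0$ of at most $2L+3$ indices and a product $\gamma$ of folds within $J_0$ such that $J_0$ contains a reservoir of size $L$ for $\gamma x$.
\end{lem}

\begin{proof}
Group the sides into \emph{levels} according to $|x_i|$. Let $B$ be the top level, where $|x_i|$ is largest. Since $\sum x_i=0$, we have $|B|\ge2$. If $i\in B$ and $j\notin B$, then $r_{jl}$ with $l=i$ \emph{exchanges} the levels of $i$ and $j$: up to factors in $1+p\ZZ_p$, the new $x_j$ is the old $x_i$, and the new $y_i$ is the old $y_j$.

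Suppose that $|B|<L$, and let $B'$ be the second level. Say that $y_B$ or $x_{B'}$ \emph{cancels} if it is smaller in absolute value than its summands. To leading order, exchanging $i\in B$ with $j\in B'$ adds $(m_j-m_i)/x_i$ to $y_B$ and $(m_i-m_j)/y_j$ to $x_{B'}$. So a sum that cancels before an exchange does not cancel after it.

If $y_B$ cancels, fix $j$. At most one choice of $i$ makes $x_{B'}$ cancel afterwards, so one exchange ensures that neither cancels. If only $x_{B'}$ cancels, one exchange either succeeds or leads to the previous case. Thus after at most two exchanges, neither sum cancels. Now $|x_B|=|x_{B'}|$, and $r_B$ brings all of $B$ to the level of $B'$. The new top level is $B\cup B'$.

Repeat this until $|B|\ge L$. After each round, all indices used so far lie in the top level, so at most $L+1$ indices are used in total. If $B$ contains every side, it is a reservoir, because $p\nmid\Delta$. If $B$ is not a reservoir, exchange some $i\in B$ with some $j\notin B$. To leading order, this replaces $(x_i,m_i/x_i)$ by $(x_i,m_j/x_i)$, which has a different slope, so the new top level is a reservoir. Finally, choose $L$ of its sides including a non-parallel pair, and let $J_0$ consist of these and the indices used.
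\end{proof}

\begin{cor}\label{cor:three}
Let $J$ be any set of three indices and $V\subseteq(\QQ_p^\times)^J$ a nonempty open set. Then $x\leadsto\{x'\mid(x'_j)_{j\in J}\in V\}$ for every generic $x\in X(\QQ_p)$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:levels} with $L=L(L(3))$. As $n$ is large, there is a set $I$ of $L(3)$ indices disjoint from $J_0\cup J$. Let $U$ be the open set on which the sides in $I$ are units, not all parallel modulo $p$. By Proposition~\ref{prp:steer}, $\gamma x\leadsto U$. Since $\gamma$ does not move the sides in $I$, we have $x\leadsto U$. Now apply Proposition~\ref{prp:steer} again, with the reservoir $I$.
\end{proof}

At the real place the issue is the one met in \cite[\S2]{Sink}: a real fiber may have an oval that no section reaches. Here we are free to choose the fibration. Call $x\in X(\RR)$ \emph{exceptional} if the $m_i$ all have the same sign and all but one of the $x_i$ have the same sign. If $x_n$ is the odd one out, then by the Cauchy--Schwarz inequality,
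$$|m_n|=\sum_{i<n}|x_i|\cdot\sum_{i<n}|y_i|\ge\Big(\sum_{i<n}\sqrt{|m_i|}\Big)^2.$$
Equality is excluded by $\Delta\neq0$. So exceptional points occur only in the case singled out in Theorem~\ref{thm:main}(ii).

\begin{lem}\label{lem:real}
If $x\in X(\RR)$ is generic and not exceptional, then for some triple of sides, the component through $x$ of the corresponding real cubic contains a base point.
\end{lem}

\begin{proof}
Consider the triple $\{1,2,3\}$, and suppose that the component through $x$ has no base point. Then it is a circle in $X(\RR)$, along which the signs of the $x_i$ are constant. The nonconstant function $x_3$ has a maximum and a minimum on this circle, and at both points $z_1$ is parallel to $z_2$. This requires $m_1m_2>0$. If the masses have different signs, we are done after relabeling.

Otherwise we may assume that all $m_i>0$, since $X_{-m}=X_m$. At least two $x_i$ have each sign. Relabeling, and replacing $x$ by $-x$ if necessary, we may assume that $x_1,x_2>0>x_3$ and $x_1\ge|x_3|$. Then $(s,s')=z_1+z_2+z_3$ has $s>0$. On the circle,
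$$m_{\{1,2\}}=ss'+m_3-s'x_3-sm_3/x_3$$
is a strictly convex function of $x_3<0$. On the other hand, $m_{\{1,2\}}\ge(\sqrt{m_1}+\sqrt{m_2})^2$, with equality when $z_1$ is parallel to $z_2$. A strictly convex function cannot attain its minimum at both ends of an interval, so we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Non-exceptional real points exist: add the two polygons obtained by splitting the indices into two large sets and, in each, choosing nonzero real $y_i$ with sum zero and $\sum x_i\neq0$, after rotating one of them so that the two sums $\sum x_i$ are opposite. Each set then contains both signs of $y_i$. So (i) follows from (ii). The exceptional points form an open and closed set. It therefore suffices to show, for every $S$, that $\chi(x)=1$ whenever $x=(x_v)_{v\in S}$ has generic components and $x_\infty$ is not exceptional.

Take a triple as in Lemma~\ref{lem:real}, say $\{1,2,3\}$, with base point $P$ and translation $\tau$. The base of this fibration is the torus with coordinates $x_4,\dots,x_n$. It satisfies weak approximation, and each $\tau^kP$ is a section over $\QQ$ of the family of smooth cubics. So for each $k$, any collection of local points on $\tau^kP$ is a limit of rational points of this family.

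For each prime $p\in S$, choose a transcendental $d_p\in\QQ_p$. Choose small discs $D_p\ni d_p$ and an even integer $Q$ such that for $d\in D_p$, the cubic $C(m_1,m_2,m_3;d)$ is smooth and $\tau^Q$ is translation by a point of a small pro-$p$ subgroup. As in Lemma~\ref{lem:const}, the map $(d,t)\mapsto\tau^{Qt}P$ from $D_p\times\ZZ_p$ to the elliptic surface is a local isomorphism at $(d_p,0)$. So there is a nonempty open set $V_p\subset(\QQ_p^\times)^3$ of triples $(x_1,x_2,x_3)$ that give points in its image.

Apply Corollary~\ref{cor:three} at each prime of $S$ in turn. This changes neither $\chi(x)$ nor the other components, so we may assume that the first three coordinates of $x_p$ lie in $V_p$ for every $p\in S$. Then $x_p=\tau^{Qt_p}P$ in its fiber, for some $t_p\in\ZZ_p$. On the real fiber, $\tau^Q$ is an irrational rotation of the circle containing $P$ and $x_\infty$. By the Chinese remainder theorem and Kronecker's theorem, there are integers $k$ for which $\tau^{Qk}P$ tends to $x_v$ at all $v\in S$ simultaneously. Hence $\chi(x)=1$.
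\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wwa}]
The map $X\to X/\GG_m$ has a section, and the $\QQ_p$-points of $X/\GG_m$ are dense in those of the smooth variety $\overline X$. So $\overline X$ satisfies weak weak approximation. This implies the Hilbert property, by the theorem of Colliot-Th\'el\`ene and Ekedahl \cite[\S3.5]{Ser}. Since $X$ is smooth modulo every $p\nmid\Delta$, the last claim follows from Hensel's lemma and Theorem~\ref{thm:main}(i).
\end{proof}

\begin{rem}
We have not computed $N$, which depends on the exponent in Theorem~\ref{thm:bourgain}. The method needs many commuting translations, so it does not reach the K3 surfaces of \cite{Sink} or the threefolds of \cite{HV}. We also do not know whether exceptional real points can be approximated, what happens at the primes dividing $\Delta$, or whether the analogous theorem holds for large $n_3$ configurations with no pinned points.
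\end{rem}

\begin{thebibliography}{BFKNS21}

\bibitem[BH04]{BH} Y. Benoist and D. Hulin, \emph{It\'eration de pliages de quadrilat\`eres}, Invent. Math. \textbf{157} (2004), 147--194.

\bibitem[BFKNS21]{BFKNS} K. B\"onisch, F. Fischbach, A. Klemm, C. Nega, and R. Safari, \emph{Analytic structure of all loop banana integrals}, J. High Energy Phys. (2021), no.~5, 066.

\bibitem[Bou12]{Bou} J. Bourgain, \emph{A modular Szemer\'edi--Trotter theorem for hyperbolas}, C. R. Math. Acad. Sci. Paris \textbf{350} (2012), 793--796; arXiv:1208.4008.

\bibitem[BGS26]{BGS} J. Bourgain, A. Gamburd, and P. Sarnak, \emph{Strong approximation and Diophantine properties of Markoff triples}, J. Amer. Math. Soc. \textbf{39} (2026), 177--204.

\bibitem[CD23]{CD} S. Cantat and R. Dujardin, \emph{Dynamics of automorphism groups of projective surfaces: classification, examples and outlook}, arXiv:2310.01303.

\bibitem[Che24]{Chen} W. Y. Chen, \emph{Nonabelian level structures, Nielsen equivalence, and Markoff triples}, Ann. of Math. \textbf{199} (2024), 301--443.

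\bibitem[CZ17]{CZ} P. Corvaja and U. Zannier, \emph{On the Hilbert property and the fundamental group of algebraic varieties}, Math. Z. \textbf{286} (2017), 579--602.

\bibitem[GM24]{GM} D. Gvirtz-Chen and G. Mezzedimi, \emph{Non-thin rational points for elliptic K3 surfaces}, preprint (2024).

\bibitem[Hu26]{Hu} X. Hu, \emph{Lower bounds for some value sets over finite fields: incidence geometry and Bourgain's group expansion theorem}, arXiv:2609.05652.

\bibitem[HV05]{HV} K. Hulek and H. Verrill, \emph{On modularity of rigid and nonrigid Calabi--Yau varieties associated to the root lattice $A_4$}, Nagoya Math. J. \textbf{179} (2005), 103--146.

\bibitem[KNS26]{KNS} A. Konstantinou, G. Navone, and H. Spencer, \emph{On the $p$-adic density of rational points on split Kummer surfaces}, arXiv:2612.02165.

\bibitem[KS06]{KS} M. Kontsevich and Y. Soibelman, \emph{Affine structures and non-archimedean analytic spaces}, The unity of mathematics, Progr. Math. \textbf{244}, Birkh\"auser, 2006, 321--385.

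\bibitem[Pan13]{Pan} R. Pannekoek, \emph{On $p$-adic density of rational points on K3 surfaces}, preprint (2013).

\bibitem[SX91]{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. \textbf{64} (1991), 207--227.

\bibitem[SS10]{SS} M. Sch\"utt and T. Shioda, \emph{Elliptic surfaces}, Adv. Stud. Pure Math. \textbf{60} (2010), 51--160.

\bibitem[Ser08]{Ser} J.-P. Serre, \emph{Topics in Galois theory}, 2nd ed., A K Peters, 2008.

\bibitem[Sin23]{Sink} E. Sink, \emph{Line configurations and K3 surfaces}, arXiv:2312.07542.

\bibitem[Stu91]{Stu} B. Sturmfels, \emph{Computational algebraic geometry of projective configurations}, J. Symbolic Comput. \textbf{11} (1991), 595--618.

\bibitem[Suz21]{Suz} F. Suzuki, \emph{Higher-dimensional Calabi--Yau varieties with dense sets of rational points}, arXiv:2102.12966.

\bibitem[SD13]{SD} P. Swinnerton-Dyer, \emph{Density of rational points on certain surfaces}, Algebra Number Theory \textbf{7} (2013), 835--851.

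\end{thebibliography}

\end{document}
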